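\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\title{Absence of ballistic transport \\ for random Schr\"odinger operators \\
and the velocity of edge currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Tr}{\mbox{\rm Tr}}
\newcommand{\TV}{{\mathcal T}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\one}{{\bf 1}}
\newcommand{\om}{\omega}
\newcommand{\HS}{{\rm HS}}
\newcommand{\Pac}{P_{\rm ac}}
\newcommand{\bew}{\noindent{\bf Proof:}\ }
\newcommand{\eb}{\hfill $\Box$\vspace{.2cm}}

\begin{document}

\maketitle

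\begin{abstract}
The Anderson model is shown to have no ballistic transport, in every dimension, for every non-degenerate single-site distribution, and with or without magnetic field. No assumption is made on the spectrum. The reason is an ergodic theorem: on the absolutely continuous subspace, every covariant constant of motion is a function of the energy. On a half-space, it implies that all extended boundary states of a given energy in a bulk gap move with the same velocity, the quantized edge conductance divided by their density of states. Ballistic transport in the bulk is also excluded for continuous alloy-type operators with a covering condition, among them random Landau Hamiltonians.
\end{abstract}

\section{Introduction}

An electron in a perfect crystal moves ballistically \cite{AK}. Impurities, however weak, are expected to put an end to this. The edge channels of quantum Hall systems are the exception: the current they carry in a bulk gap is quantized and hence not affected by disorder. This was proven for discrete models in \cite{KRS} and for continuous ones by Kellendonk and Schulz-Baldes \cite{KS}. The usual picture of the Hall effect also contains the converse statement, that every ballistic motion which is not protected in this way is destroyed by the impurities. This converse is the subject of the present work.

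\vspace{.2cm}

Let $H$ be the Anderson Hamiltonian on $\ZZ^d$, possibly with a periodic background and a constant magnetic field. The dimension is arbitrary, and so is the distribution of the independent potential values, as long as it is not a point mass. It will be shown that almost surely
\begin{equation}
\label{eq-intro1}
\lim_{t\to\pm\infty}\;\frac{1}{t^2}\;
\big\|\,|\vec X|\,e^{-\imath tH}\psi\,\big\|^2\;=\;0
\end{equation}
for all $\psi$ in the domain of the position operator $\vec X$ (Theorem~\ref{thm-bulk}). In the language of linear response, there is no Drude weight at any energy. The same is proven for continuous alloy-type operators in dimension $d\leq 3$, in particular for the random Landau Hamiltonian, the centers of the Landau bands included.

\vspace{.2cm}

Behind (\ref{eq-intro1}) stands a quantum version of the ergodic hypothesis. If $A=(A_\om)$ is any bounded covariant family of operators commuting with $H$, then there is a non-random function $a$ such that
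\begin{equation}
\label{eq-intro2}
A\,\Pac\;=\;a(H)\,\Pac\mbox{ , }
\end{equation}
where $\Pac$ projects on the absolutely continuous subspace (Theorem~\ref{thm-ergodic}). On extended states, time averages therefore equal microcanonical averages. This remains true for the restriction of $H$ to a half-space, at energies in a gap of the bulk operator. There the microcanonical average of the current is a topological invariant, and one obtains for the motion along the boundary (Theorem~\ref{thm-edge})
\begin{equation}
\label{eq-intro3}
\lim_{t\to\pm\infty}\;\frac{1}{t}\;e^{\imath tH}X_k\,e^{-\imath tH}\,\psi
\;=\;\frac{\nu_k}{2\pi\,n(H)}\;\Pac\,\psi\mbox{ , }
\qquad k=1,\ldots,d-1\mbox{ . }
\end{equation}
Here $\nu_k/2\pi$ is the quantized edge conductance in direction $k$ and $n$ is the density of absolutely continuous boundary states. Thus there is ballistic motion in a gap if and only if $\vec\nu\neq 0$, and it goes only in the direction of $\vec\nu$. For $d=3$ this is the one-way motion on the surface of a layered Hall system predicted in \cite{CD,BF}. It is obtained here without any perturbative assumption, even if the clean surface has states moving in all directions.

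\vspace{.2cm}

Simon proved (\ref{eq-intro1}) for operators with pure point spectrum \cite{Si90}. This covers the regimes of Anderson localization and, by the recent preprint \cite{OA2}, the model on $\ZZ^2$ with uniform distribution and no magnetic field. It cannot give the general case, because for $d\geq 3$ there is absolutely continuous spectrum at weak disorder according to \cite{OA1}. In this regime, diffusion has been established up to times depending on the coupling constant \cite{ESY,BDH}. For the random Landau Hamiltonian the spectral type near the band centers is unknown, and there are lower bounds on the transport \cite{GKS}. To our knowledge, nothing better than the trivial ballistic upper bound was available for $t\to\infty$ in either case. Let us also point out that the analogue of (\ref{eq-intro1}) is false on trees \cite{AW}. At a boundary, one-way propagation was derived for weak disorder from positive commutators \cite{DP,FGW}, and index arguments yield absolutely continuous edge spectrum in gaps and mobility gaps \cite{BW,BY}. An index only counts the difference between forward and backward channels, so that it does not determine the motion of the individual states.

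\vspace{.2cm}

The limits of the results are as follows. No rate is obtained in (\ref{eq-intro1}), and the diffusive law conjectured in \cite[Problem~3]{Si00} remains open. In the continuum, the coupling constants must take infinitely many values. Moreover, (\ref{eq-intro2}) and (\ref{eq-intro3}) are proven there only if the shape of the impurities fluctuates sufficiently, whereas for (\ref{eq-intro1}) a single shape with a covering condition is enough.

\vspace{.2cm}

The central step is Proposition~\ref{prop-key}: a covariant constant of motion is intertwined by both wave operators associated with a change of finitely many impurities. It therefore commutes with all the resulting scattering matrices, and these act irreducibly (Section~\ref{sec-constants}). The scheme resembles Hopf's proof of ergodicity for hyperbolic flows, with the two wave operators in the role of the stable and unstable foliations. The singular spectrum is dealt with in Section~\ref{sec-smooth}. For a single impurity shape, irreducibility is replaced by the construction of an opaque wall (Section~\ref{sec-wall}).

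\section{Random magnetic Hamiltonians}
\label{sec-Ham}

Discrete and continuous models are treated side by side. In both cases $H_\om=H_0+V_\om$, where $H_0$ commutes with magnetic translations $U(j)$, $j\in\ZZ^d$. These are the shifts by $j$ followed by multiplication with a phase function, and they form a projective representation of $\ZZ^d$. The magnetic field is allowed to vanish. The potential is
$$
V_\om\;=\;\sum_\lambda\,\om_\lambda\,u_\lambda\mbox{ , }
$$
where the $\om_\lambda$ are independent real random variables with a common distribution $\mu$. Their joint distribution is denoted by $\PP$ and the average by $\EE$.

\vspace{.2cm}

In the {\it discrete} case, $d$ is arbitrary and the Hilbert space is $\ell^2(\ZZ^d\times\{1,\ldots,N\})$. The points of $\ZZ^d\times\{1,\ldots,N\}$ are called sites. The operator $H_0$ is self-adjoint and of finite range. Two sites $x\neq y$ are neighbors if $\langle x|H_0|y\rangle\neq 0$. The hypothesis is:

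\begin{itemize}
\item[(D)] The graph of neighbors is connected, the $u_\lambda$ are the indicator functions of the individual sites, and $\mu$ is not a point mass.
\end{itemize}

In the {\it continuous} case, $d\leq 3$ and the Hilbert space is $L^2(\RR^d)$. Here $H_0=\frac12\sum_k D_k^2+V_0$, where $D_k=-\imath\partial_k-a_k$ with a linear vector potential $\vec a$, and $V_0$ is bounded and $\ZZ^d$-periodic. The indices are pairs $\lambda=(j,m)$ with $j\in\ZZ^d$ and $m$ in a finite or countable set, and $u_{j,m}(x)=u_m(x-j)$. The profiles $u_m$ are real, supported in a common ball, and satisfy $\sum_m\|u_m\|_\infty<\infty$. The support of $\mu$ is supposed to be compact and infinite. Furthermore, one of the following is required:

\begin{itemize}
\item[(C1)] $u_1\geq 0$ and $\sum_j u_1(x-j)>0$ for almost all $x$.
\item[(C2)] There is a ball $O$ such that those $u_m$ which vanish outside of $O$ span a dense subspace of $L^2(O)$.
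\end{itemize}

\noindent {\bf Example:} Condition (C1) with a single profile describes the usual alloy-type models. It holds for the Landau operator with the potential constructed in \cite[Sec.~2]{KS}, if the bump is strictly positive inside the unit cell. Condition (C2) can be met by adding to any alloy-type potential a random fine structure of arbitrarily small amplitude. \hfill $\diamond$

\vspace{.2cm}

Besides these {\it bulk} operators, their restrictions to the {\it half-space} $x_d>0$ with Dirichlet boundary conditions will be considered for $d\geq 2$. They are also denoted by $H_\om$, and (D) is then understood to require that the restricted graph is connected. Set $r=d$ in the bulk and $r=d-1$ on the half-space. Then $\ZZ^r$ acts ergodically on the configurations, and
\begin{equation}
\label{eq-cov}
U(j)\,H_\om\,U(j)^*\;=\;H_{j\cdot\om}\mbox{ , }\qquad j\in\ZZ^r\mbox{ . }
\end{equation}
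In the continuous case, let $c_0$ be such that $V_0+V_\om+c_0\geq 1$. As $d\leq 3$, the diamagnetic inequality \cite{Si82} implies the Hilbert-Schmidt bound
\begin{equation}
\label{eq-HS}
\|\one_R\,(H_\om+W+c_0)^{-1}\|_\HS^2\;\leq\;c\,|R|
\end{equation}
for every set $R$ of finite volume $|R|$ and every bounded potential $W\geq 0$. Here and below, $c$ stands for varying constants and $\one_R$ for the indicator function of $R$.

\section{Covariant families and their traces}

Let $\Aa$ be the von Neumann algebra of essentially bounded, weakly measurable operator families $A=(A_\om)$ which transform as in (\ref{eq-cov}). It contains the bounded functions of $H$ and the projection $\Pac$. Let $\chi$ be the indicator function of the cell $\{0\leq x_l<1,\ l=1,\ldots,r\}$ and $\chi_j$, $j\in\ZZ^r$, its translates. Then
$$
\TV(A)\;=\;\EE\;\Tr(\chi A_\om\chi)
$$
is a faithful, normal and semifinite trace on $\Aa$ (see {\sl e.g.} \cite{BES,LPV}). It is the trace per unit volume in the bulk, and the trace per unit boundary area on the half-space. The norm $\|A\|_\TV=\TV(A^*A)^{1/2}$ satisfies
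\begin{equation}
\label{eq-tracial}
\EE\,\|A\chi_j\|_\HS^2\;=\;\|A\|_\TV^2\;=\;\|A^*\|_\TV^2\mbox{ , }
\qquad
\|AB\|_\TV\;\leq\;\|A\|_\TV\,\|B\|\mbox{ . }
\end{equation}

An open interval $\Delta$ is called {\it admissible} if $\TV(\one_I(H))<\infty$ for all compact intervals $I\subset\Delta$. In the bulk, $\Delta=\RR$ is admissible. On the half-space, admissibility is the familiar traceclass property of the gaps of the bulk operator, see \cite[Cor.~2]{KS} and \cite{PS}. From now on, $\Delta$ is admissible (and equal to $\RR$ in the bulk), $I\subset\Delta$ is a compact interval, and
$$
P\;=\;\one_I(H)\mbox{ . }
$$

Fix a direction $k\leq r$ and write $X=X_k$. Currents through the hyperplane $x_k=0$ belong to the larger algebra $\Mm\supset\Aa$ of families which are covariant only under the translations with $j_k=0$. Its trace $\tau$ is defined like $\TV$, with the condition on $x_k$ dropped from the cell. The associated scalar product is $\langle A,B\rangle_\tau=\tau(A^*B)$, and the analogue of (\ref{eq-tracial}) holds. For integer $m$, let $\Sigma_m$ be the indicator function of the slab $-m\leq x_k<m$. Then
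\begin{equation}
\label{eq-slab}
\|\Sigma_m A\|^2_\tau\;=\;2m\,\|A\|^2_\TV\mbox{ , }\qquad A\in\Aa\mbox{ . }
\end{equation}

\section{Currents and asymptotic velocities}
\label{sec-currents}

Let $\alpha_t(B)=e^{\imath tH}Be^{-\imath tH}$. The current operator $J=\imath[H,X]$ is bounded in the discrete case and equal to $D_k$ in the continuous one. In both cases $JP\in\Aa$. It is standard \cite{RaS} that the time evolution preserves the set of vectors $\psi$ in the domain of $X$ which, in the continuous case, also lie in the form domain of $H$, and that for these
\begin{equation}
\label{eq-heis}
\alpha_t(X)\,\psi\;=\;X\psi+\int_0^t ds\;\alpha_s(J)\,\psi\mbox{ . }
\end{equation}
Moreover, for $f\in C_c^\infty(\RR)$ the operator $f(H)$ preserves the domain of $X$, and $\nabla f(H)=\imath[f(H),X]$ belongs to $\Aa$.

\begin{prop}
\label{prop-velocity}
The limit
$$
\Vv_I\;=\;\lim_{t\to\pm\infty}\;\frac1t\int_0^t ds\;\alpha_s(PJP)
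$$
exists in the norm $\|\cdot\|_\TV$ and is a self-adjoint element of $P\Aa P$ commuting with $H$. Almost surely,
\begin{equation}
\label{eq-strong}
\lim_{t\to\pm\infty}\;\frac1t\int_0^t ds\;\alpha_s(J)\,\psi\;=\;\Vv_I\,\psi
\qquad\mbox{for all }\;\psi\in\mbox{\rm Ran}\,P\mbox{ . }
\end{equation}
\end{prop}

\bew The trace is finite on $P\Aa P$ and invariant under $\alpha$, so the first claim is the mean ergodic theorem. Call the averages $\Vv(t)$. Lance's theorem \cite{Lan} states that, for an automorphism of a von Neumann algebra preserving a faithful normal state, the ergodic averages $b_n$ of any element converge almost uniformly. This means that $\|(b_n-b_\infty)e\|\to 0$ for projections $e$ whose complement has arbitrarily small weight. Apply it to $\alpha_{\pm1}$ and $\Vv(1)$. For each $\epsilon>0$ one gets a projection $e\leq P$ with $\TV(P-e)<\epsilon$ and $\|(\Vv(t)-\Vv_I)e\|\to 0$. As $P\chi$ is almost surely Hilbert-Schmidt,
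$$
\limsup_{t\to\pm\infty}\;\|(\Vv(t)-\Vv_I)\chi\|_\HS\;\leq\;2\,\|PJP\|\;\|(P-e)\chi\|_\HS\mbox{ . }
$$
The last factor has mean square less than $\epsilon$, so the l.h.s. vanishes almost surely. By covariance and uniform boundedness, $\Vv(t)\to\Vv_I$ strongly for almost all $\om$.

Now let $I'\subset\Delta$ be a compact interval containing a $\delta$-neighborhood of $I$, and $P'=\one_{I'}(H)$. The time averages of $P'JP$ converge strongly to $\Vv_{I'}P=P\Vv_{I'}P=\Vv_I$. The remainder $C=(1-P')JP$ is bounded and only connects energies differing by at least $\delta$. Hence $\int ds\,\phi(s)\alpha_s(C)=0$ for a Schwartz function $\phi$ with unit integral whose Fourier transform is supported in $(-\delta,\delta)$. Writing $C=\int ds\,\phi(s)(C-\alpha_s(C))$ shows that the time averages of $C$ are of order $1/|t|$ in norm. \eb

The mean value of the velocity is a rigid quantity.

\begin{lem}
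\label{lem-current}
There is a constant $\nu_k$, depending only on $\Delta$, such that for all $I$ and all bounded Borel functions $f$
\begin{equation}
\label{eq-current}
\TV(\Vv_I f(H))\;=\;\TV(PJP\,f(H))\;=\;\frac{\nu_k}{2\pi}\int_I dE\;f(E)\mbox{ . }
\end{equation}
In the bulk, $\nu_k=0$.
\end{lem}

\bew The first equality follows from the invariance of $\TV$. As $I$ varies, the middle expression defines a signed Radon measure on $\Delta$. It is a multiple of the Lebesgue measure if it annihilates $F'$ for all $F\in C_c^\infty(\Delta)$. Choose $g\in C_c^\infty(\Delta)$ equal to $1$ near the support of $F$, and $I\supset\mbox{supp}(g)$. By (\ref{eq-heis}), $\nabla e^{\imath tH}=\imath\int_0^t ds\,e^{\imath sH}Je^{\imath(t-s)H}$. Fourier transformation and cyclicity therefore give
$$
\TV(g(H)\,\nabla F(H))=\TV(PJP\,F'(H))\mbox{ , }\qquad
\TV((\nabla g(H))F(H))=\TV(PJP\,(g'F)(H))=0\mbox{ . }
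$$
By the Leibniz rule, the sum of the two is $\TV(\nabla F(H))=\imath\,\EE\,\Tr([\chi F(H)\chi,\chi X])$. This vanishes because $\chi F(H)\chi$ is traceclass and $\chi X$ is bounded.

In the bulk one has $\Delta=\RR$. The measure is finite in the discrete case, and vanishes below the spectrum in the continuous case. Both force $\nu_k=0$. \eb

\section{States carrying a current}
\label{sec-smooth}

A family $\Psi\in\Mm$ will be called {\it smooth} for $H$ if $\|\Psi\|_\tau<\infty$, $\Psi=\one_I(H)\Psi$ and
$$
\|\one_\Gamma(H)\,\Psi\|^2\;\leq\;|\Gamma|\qquad\mbox{for all intervals }\Gamma\mbox{ . }
$$
By Kato's theory \cite[Thms.~XIII.23, XIII.25]{RS}, the range of $\Psi_\om$ then lies in the absolutely continuous subspace of $H_\om$, and $\int dt\,\|\Psi_\om^*e^{\imath tH_\om}\phi\|^2\leq 2\pi\|\phi\|^2$ for all $\phi$. Let $C$ be bounded and apply this to $\phi=\one_I(H)C^*\phi_n$, where $\phi_n$ runs through an orthonormal basis. This yields
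\begin{equation}
\label{eq-kato}
\int_\RR dt\;\|C\,e^{-\imath tH}\Psi\|^2\;\leq\;2\pi\,\|C\,\one_I(H)\|^2\mbox{ , }
\end{equation}
both for the Hilbert-Schmidt norm at fixed $\om$ and, if $C\in\Mm$, for the norm $\|\cdot\|_\tau$.

\vspace{.2cm}

Let $\theta$ be a smooth function increasing from $0$ to $1$, with $\theta'$ supported in $[-1,1]$ and $\sum_{n\in\ZZ}\theta'(x-n)=1$. Set $\Pi=\theta(X)$. The following result belongs to the circle of ideas relating traces of commutators to absolutely continuous spectrum, compare \cite{CP}.

\begin{prop}
\label{prop-smooth}
Let $Q\in\Aa$ be a projection commuting with $H$ such that $Q\leq P$ and $\TV(Q\Vv_I)\neq 0$. Then there is a non-zero smooth family $\Psi=Q\Psi$.
\end{prop}

\bew Let $K=\imath[HQ,Q\Pi Q]=Q\,\imath[H,\Pi]\,Q$. In the continuous case $\imath[H,\Pi]=\frac12(\theta'(X)J+J\theta'(X))$, and in the discrete case it is bounded and supported in a slab. Hence $K$ is $\tau$-traceclass by (\ref{eq-slab}). The translates of $\imath[H,\Pi]$ in direction $k$ add up to $J$. Decomposing $\tau(K)$ into the contributions of the unit slabs and shifting each of them to the origin, one finds
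$$
\tau(K)\;=\;\TV(QJQ)\;=\;\TV(Q\Vv_I)\;\neq\;0\mbox{ . }
$$
Set $\beta=|\tau(K)|/4$. Choose a spectral projection $p\leq Q$ of $K$ with $\tau(p)<\infty$ and $\tau(|K|(1-p))\leq\beta$, and put $M=2\tau(p)/\beta$. For $\eta>0$ and $E\in\RR$ define
$$
Y\;=\;Q\left(\frac{1}{\pi}\,\frac{\eta}{(H-E)^2+\eta^2}\right)^{\frac12}\mbox{ , }\qquad
F\;=\;p\,Y^2p\mbox{ , }\qquad e\;=\;p\,\one_{[0,M]}(F)\mbox{ . }
$$
Then $\int dE\,Y^2=Q$. As $\|Y(H-E)\|\,\|Y\|\leq1/\pi$ and $K$ is a commutator with $H-E$, one has $\|YKY\|\leq 1$. Now split
$$
YKY\;=\;Y(pKp-eKe)Y\;+\;YK(1-p)Y\;+\;YeKeY\mbox{ . }
$$
Since $pKp-eKe=(p-e)Kp+eK(p-e)$, the support projection $q$ of the first summand satisfies $\tau(q)\leq 2\tau(p-e)\leq 2\tau(F)/M$. Estimate $\tau(qYKY)$ by the norm bound and $\tau((1-q)YKY)$ by the trace norms of the other two summands:
$$
|\tau(YKY)|\;\leq\;\frac{2}{M}\,\tau(F)+\tau(Y|K|(1-p)Y)+\|K\|\,\tau(Fe)\mbox{ . }
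$$
Integration over $E$ gives $4\beta\leq 2\beta+\|K\|\int dE\,\tau(Fe)$. Energies outside of $I'=I+[-1,1]$ contribute at most $c\,\eta$ to the last integral. Therefore
$$
\Psi_\eta\;=\;\int_{I'}dE\;Y^2e\qquad\mbox{satisfies}\qquad\tau(p\Psi_\eta)\;\geq\;\beta/\|K\|
$$
for small $\eta$, and also $\Psi_\eta=Q\Psi_\eta p$. Because $\|eY\|^2=\|eFe\|\leq M$,
$$
\|\Psi_\eta^*\phi\|\;\leq\;M^{\frac12}\int_{I'}dE\;\|Y\phi\|\mbox{ . }
$$
By the Cauchy-Schwarz inequality, $\|\Psi_\eta\|^2\leq M|I'|$. If $\phi=\one_\Gamma(H)\phi$, treat the $\delta$-neighborhood of $\Gamma$ and its complement separately to get
$$
\|\one_\Gamma(H)\Psi_\eta\|\;\leq\;M^{\frac12}\left((|\Gamma|+2\delta)^{\frac12}+(|I'|\,\eta/\delta)^{\frac12}\right)\mbox{ . }
$$
Let $\Psi_0$ be a weak-$*$ limit point in $\Mm$ for $\eta\to0$. It is non-zero because $\tau(p\,\cdot\,)$ is a normal functional. It satisfies $\Psi_0=Q\Psi_0p$, hence $\|\Psi_0\|_\tau<\infty$, and $\|\one_\Gamma(H)\Psi_0\|^2\leq M|\Gamma|$. Thus $\Psi=M^{-1/2}\Psi_0$ has the desired properties. \eb

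\begin{cor}
\label{cor-singular}
$\Vv_I=\Vv_I\Pac$.
\end{cor}

\bew As $\Vv_I$ commutes with $H$, it commutes with $\Pac$. If one of the projections $Q=(1-\Pac)\one_{(0,\infty)}(\pm\Vv_I)$ were non-zero, then $\TV(Q\Vv_I)\neq0$ by faithfulness. Its range would contain absolutely continuous vectors by Proposition~\ref{prop-smooth}, which is absurd. \eb

\section{Scattering by finitely many impurities}
\label{sec-scatt}

Let us first recall what is needed from traceclass scattering theory \cite[Ch.~5,~6]{Yaf}. The configuration $\om$ is fixed. Let $v$ be a bounded real potential supported in a bounded region $R$. Since $\one_R(H-\imath)^{-1}$ is Hilbert-Schmidt, the wave operators
$$
\Omega_\pm\;=\;\mbox{s-}\!\!\lim_{t\to\pm\infty}e^{\imath t(H+v)}e^{-\imath tH}\Pac
$$
exist and are complete. Diagonalize $H\Pac$ on a direct integral $\int^\oplus dE\,\Kk(E)$. Every bounded operator $A$ commuting with $H$ acts on it by operators $A(E)$ in the fibers. For almost all $E$, the limit
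$$
G\;=\;\lim_{\eta\downarrow0}\;\one_R\,(H-E-\imath\eta)^{-1}\,\one_R
$$
exists in Hilbert-Schmidt norm, and there is a Hilbert-Schmidt operator $Z:L^2(R)\to\Kk(E)$ mapping $\phi$ to the component of $\Pac\phi$ at energy $E$. If $R$ runs through an exhausting sequence, these operators extend each other and the union of their ranges is dense in $\Kk(E)$. For each $v$ and almost all $E$, the operator $1+Gv$ is invertible, and the scattering operator $S=\Omega_+^*\Omega_-$ is given by
\begin{equation}
\label{eq-Smatrix}
S(E)\;=\;1-2\pi\imath\;Z\,v\,(1+Gv)^{-1}Z^*\mbox{ . }
\end{equation}

An element $A\in P\Aa P$ commuting with $H$ will be called a {\it constant of motion}. Apart from measurability, nothing is assumed about its dependence on $\om$.

\begin{prop}
\label{prop-key}
Let $A$ be a constant of motion and $\Lambda$ a finite set of indices. Let $\om'$ be obtained from $\om$ by replacing the $\om_\lambda$, $\lambda\in\Lambda$, by independent copies. Then the wave operators of the pair $H_{\om'},H_\om$ satisfy almost surely
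$$
A_{\om'}\,\Omega_\pm\;=\;\Omega_\pm\,A_\om\mbox{ , }
$$
and $A_\om$ commutes with $S=\Omega_+^*\Omega_-$.
\end{prop}

\bew The family $A$ is first approximated by families which depend on the potential only locally. Define $A^n$ by its blocks. If $|i-j|>n$, set $\chi_iA^n\chi_j=0$. Otherwise, let $\chi_iA^n\chi_j$ be the conditional expectation of $\chi_iA\chi_j$ given the variables attached to the lattice points within distance $n$ of the cell $j$. Then $A^n$ is covariant and bounded. As $\|A\|_\TV<\infty$, the blocks are almost surely Hilbert-Schmidt, and martingale convergence shows that $B^n=A-A^n$ satisfies $\|B^n\|_\TV\to0$. Only finitely many blocks of $A^n$ depend on the variables in $\Lambda$. Hence $A^n_{\om'}-A^n_\om$ is compact.

Because $A$ is conserved, one has in the strong sense
$$
A_{\om'}\Omega_\pm-\Omega_\pm A_\om\;=\;\lim_{t\to\pm\infty}\;e^{\imath tH_{\om'}}\,(A_{\om'}-A_\om)\,e^{-\imath tH_\om}\Pac\mbox{ . }
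$$
Let $\phi=\chi_j\phi$ and $\phi'=\chi_i\phi'$ be unit vectors. The matrix element between $\phi'$ and $\phi$ of the operator under the limit is bounded by
$$
\|(B^n_{\om'})^*e^{-\imath tH_{\om'}}\chi_i\|_\HS
\;+\;\|(A^n_{\om'}-A^n_\om)\,e^{-\imath tH_\om}\Pac\phi\|
\;+\;\|B^n_\om\, e^{-\imath tH_\om}\Pac\chi_j\|_\HS\mbox{ . }
$$
The middle term tends to zero as $t\to\pm\infty$, since $e^{-\imath tH_\om}\Pac\phi\to0$ weakly. Both $\om$ and $\om'$ are distributed according to $\PP$, and $e^{-\imath tH}$ and $\Pac$ belong to $\Aa$. By (\ref{eq-tracial}), each of the outer terms therefore has an average of at most $\|B^n\|_\TV$, {\it uniformly in $t$}. Fatou's lemma gives
$$
\EE\;\big|\langle\phi'|(A_{\om'}\Omega_\pm-\Omega_\pm A_\om)\phi\rangle\big|\;\leq\;2\,\|B^n\|_\TV\mbox{ . }
$$
Letting $n\to\infty$ proves the first claim. Applied to $A^*$, it gives $\Omega_+^*A_{\om'}=A_\om\Omega_+^*$. Hence $SA_\om=\Omega_+^*A_{\om'}\Omega_-=A_\om S$. \eb

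The conclusion extends to coupling constants which do not occur in the ensemble. For $\xi\in\CC^\Lambda$ set $v_\xi=\sum_{\lambda\in\Lambda}\xi_\lambda u_\lambda$.

\begin{prop}
\label{prop-analytic}
Let $A$ be a constant of motion, $\Lambda$ a finite set of indices, and $R$ a bounded region containing the supports of the $u_\lambda$, $\lambda\in\Lambda$. For almost all $\om$ and $E$,
\begin{equation}
\label{eq-commute}
\big[\,A_\om(E)\,,\,Z\,v_\xi\,(1+Gv_\xi)^{-1}Z^*\,\big]\;=\;0
\end{equation}
for all $\xi$ for which the inverse exists. In particular, for almost all $\om$ and all $\xi\in\RR^\Lambda$, $A_\om$ commutes with the scattering operator of the pair $H_\om+v_\xi,H_\om$.
\end{prop}

\bew Fix a typical $\om$ and let $\Xi=\prod_{\lambda\in\Lambda}(\mbox{supp}(\mu)-\om_\lambda)$. By Proposition~\ref{prop-key}, Fubini's theorem and (\ref{eq-Smatrix}), there is a countable dense subset of $\Xi$ on which (\ref{eq-commute}) holds for almost all $E$. Fix such an $E$.

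In the continuous case, multiply the commutator by the regularized determinant $\det_2(1+Gv_\xi)$. The product is an entire function of $\xi$ \cite[Ch.~9]{Si05}. It vanishes on $\Xi$, a product of infinite compact sets, and hence identically.

In the discrete case, multiply by $\det(1+Gv_\xi)$. For any vectors $\phi,\phi'$,
$$
\det(1+Gv_\xi)\;\langle\phi'|v_\xi(1+Gv_\xi)^{-1}\phi\rangle\;=\;
\det\big(1+(G+|\phi\rangle\langle\phi'|)v_\xi\big)-\det(1+Gv_\xi)\mbox{ . }
$$
Each variable $\xi_\lambda$ enters only one column of these determinants. The product is thus a polynomial of degree at most one in each variable. Every factor of $\Xi$ contains two points, so it again vanishes identically. The last claim follows from (\ref{eq-Smatrix}). \eb

\section{Constants of motion}
\label{sec-constants}

\begin{thm}
\label{thm-ergodic}
Suppose {\rm (D)} or {\rm (C2)}, in the bulk or on the half-space, and let $\Delta$ be admissible. If $A\in\Aa$ commutes with $H$, there is a non-random bounded Borel function $a$ such that almost surely
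$$
A\,\one_\Delta(H)\,\Pac\;=\;a(H)\,\one_\Delta(H)\,\Pac\mbox{ . }
$$
\end{thm}

\bew It is enough to treat a self-adjoint $A=AP$. Fix $\om$ and $E$ such that (\ref{eq-commute}) holds for all $\Lambda$ and all regions $R$ of an exhausting sequence. Let $q$ be a spectral projection of $A_\om(E)$. The first aim is to show that $q=0$ or $q=1$. Differentiating (\ref{eq-commute}) w.r.t. $\xi_\lambda$ gives, for small real $\xi$,
\begin{equation}
\label{eq-derivative}
q\,Z\,(1+v_\xi G)^{-1}\,u_\lambda\,(1+Gv_\xi)^{-1}Z^*\,(1-q)\;=\;0\mbox{ . }
\end{equation}

Consider the case (D). For neighbors $x,y$, the function $z\mapsto\langle x|(H_\om-z)^{-1}|y\rangle$ does not vanish identically on the upper half-plane, as it behaves like $-\langle x|H_0|y\rangle z^{-2}$ for $z\to\imath\infty$. Its boundary values are therefore almost everywhere non-zero, a fact used in a similar way by Jak\v{s}i\'c and Last \cite{JL}. One may thus assume $\langle x|G|y\rangle\neq0$ for all ordered pairs of neighbors. Take $R=\Lambda$ finite and connected, and set
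$$
\phi_x(\xi)\;=\;Z(1+v_\xi G)^{-1}|x\rangle\mbox{ , }\qquad
\tilde\phi_x(\xi)\;=\;Z(1+v_\xi G^*)^{-1}|x\rangle\mbox{ . }
$$
For a fixed $x\in\Lambda$, equation (\ref{eq-derivative}) states that $\|q\phi_x\|^2\,\|(1-q)\tilde\phi_x\|^2=0$. Both factors are real analytic near $\xi=0$, so that one of them vanishes identically there. Suppose it is the first one. Since
$$
\partial_{\xi_y}\phi_x(\xi)\;=\;-\,\langle y|G(1+v_\xi G)^{-1}|x\rangle\;\phi_y(\xi)\mbox{ , }
$$
also $q\phi_y$ vanishes near $\xi=0$ for every neighbor $y\in\Lambda$ of $x$. By connectedness this propagates to all of $\Lambda$, and $\xi=0$ gives $qZ=0$. If the second factor vanishes, the same argument shows $(1-q)Z=0$. As $\Lambda$ increases, the ranges of $Z$ become dense in $\Kk(E)$. Hence $q=0$ or $q=1$.

\vspace{.1cm}

In the case (C2), associate to $h\in\Kk(E)$ the locally square integrable function $\psi_h$ which equals $Z^*h$ on each region $R$. It vanishes only for $h=0$. One may assume that $Z(H_\om-E)\phi=0$ for a countable dense set of test functions $\phi$. Then $\psi_h$ is a weak solution of $(H_\om-E)\psi_h=0$. By elliptic regularity it has two locally square integrable derivatives, and so it is continuous. By unique continuation \cite[Thm.~17.2.6]{Hor}, it does not vanish on any open set unless $h=0$. Now let $h=qh$ and $h'=(1-q)h'$. At $\xi=0$, equation (\ref{eq-derivative}) reads $\int\overline{\psi_h}\,u_\lambda\,\psi_{h'}=0$. Due to (C2), the product $\overline{\psi_h}\psi_{h'}$ vanishes on a ball. Hence $h=0$ or $h'=0$, and again $q$ is trivial.

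\vspace{.1cm}

Consequently $A_\om(E)$ is a multiple $a(\om,E)$ of the identity. Put $a(\om,E)=0$ if $\Kk(E)=\{0\}$. This function can be chosen jointly measurable. Indeed, for an orthonormal basis $(\phi_n)$ it is the quotient of the boundary values of the Poisson integrals of the measures $\langle\phi_n|A_\om\one_{dE}(H_\om)\phi_n\rangle$ and $\langle\phi_n|\one_{dE}(H_\om)\phi_n\rangle$, taken for the first $n$ for which the denominator is positive. Up to null sets of energies, $a(\om,\cdot)$ depends only on the unitary equivalence class of the pair $(H_\om,A_\om)$. Covariance thus implies $a(j\cdot\om,E)=a(\om,E)$ almost everywhere. By Fubini's theorem and ergodicity, $a(\om,E)=a(E)$ for almost all $\om$ and $E$. \eb

Let $n(E)$ denote the density of the absolutely continuous measure $\TV(\Pac\one_{dE}(H))$ on $\Delta$. It is locally integrable.

\begin{cor}
Under the hypothesis of Theorem~{\rm\ref{thm-ergodic}}, let $B\in\Aa$ and define its microcanonical average $b$ by $\TV(B\,\Pac\one_{dE}(H))=b(E)\,n(E)\,dE$. Then, in the norm $\|\cdot\|_\TV$,
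$$
\lim_{t\to\infty}\;\frac1t\int_0^t ds\;\alpha_s(PBP)\,\Pac\;=\;b(H)\,P\,\Pac\mbox{ . }
$$
\end{cor}

\bew The limit exists by the mean ergodic theorem and is of the form $a(H)P\Pac$ by Theorem~\ref{thm-ergodic}. Taking its trace against functions of $H$ identifies $a$ with $b$. \eb

\section{Reflection at a wall}
\label{sec-wall}

This section concerns the bulk operator under the hypothesis (C1). We do not know whether the scattering matrices act irreducibly in this case. However, Proposition~\ref{prop-analytic} shows that no finite obstacle built from the impurities can reverse the asymptotic velocity of a state. This will be confronted with the fact that a high wall reflects almost everything.

\vspace{.2cm}

Choose $\rho$ so large that $w=\sum_{|j_k|\leq\rho}u_1(\,\cdot-j)$ is almost everywhere positive on the slab $|x_k|\leq3$. For $\kappa>0$ set
$$
W\;=\;\kappa\,w\mbox{ , }\qquad H'\;=\;H+W\mbox{ , }\qquad P'\;=\;\one_I(H')\mbox{ . }
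$$
The bounded functions of $H'$ belong to $\Mm$. Smooth families for $H'$ are defined as for $H$ and satisfy the analogue of (\ref{eq-kato}). Let $\Sigma=\Sigma_m$ be a slab containing the support of $W$.

Finite pieces of the wall are needed as well. Let $W_L$ be obtained by retaining only the terms with $|j_l|\leq L$ for all $l\neq k$, and let $\Omega^L_\pm$ be the wave operators of the pair $H_L=H+W_L$, $H$. Let $\chi^L$ be the indicator function of $\{-L\leq x_l<L,\ l\neq k\}$ and set
$$
\langle A,B\rangle_L\;=\;(2L)^{1-d}\;\EE\;\Tr(\chi^LA^*B\,\chi^L)\mbox{ . }
$$
On $\Mm$, this coincides with $\langle A,B\rangle_\tau$.

The next lemma is a Kato-Rosenblum theorem relative to the trace $\tau$, see \cite{LSSW} for results of this kind. The classical proof \cite[Thm.~XI.7]{RS} is adapted here because uniformity in $L$ is essential.

\begin{lem}
\label{lem-rosenblum}
Let $\Phi$ be smooth for $H$. Then the limits $\Omega'_\pm\Phi=\lim_{t\to\pm\infty}e^{\imath tH'}e^{-\imath tH}\Phi$ exist in the norm $\|\cdot\|_\tau$ and are smooth for $H'$. The same holds with $H$ and $H'$ exchanged. Furthermore,
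\begin{equation}
\label{eq-finitewall}
\lim_{L\to\infty}\;\|\Omega^L_\pm\Phi-\Omega'_\pm\Phi\|_L\;=\;0\mbox{ . }
\end{equation}
\end{lem}

\bew Consider $t\to+\infty$, the other case being symmetric. The value $L=\infty$ is included by setting $H_\infty=H'$, $W_\infty=W$ and using the scalar product of $\tau$. Put $\Phi_t=e^{-\imath tH}\Phi$. By (\ref{eq-kato}) and (\ref{eq-slab}),
$$
\epsilon(T)^2\;=\;\int_T^\infty dt\;\|\Sigma\,\Phi_t\|_\tau^2
$$
is finite and tends to $0$ as $T\to\infty$. For $t\geq s\geq T$ let $U=e^{-\imath(t-s)H_L}$ and $g(b)=\langle\Phi_{t+b},U\Phi_{s+b}\rangle_L$. Duhamel's formula gives $\|U\Phi_{s+b}-\Phi_{t+b}\|_L\leq\|W\|\,(t-s)^{1/2}\epsilon(s+b)$, so that $g(\infty)=\|\Phi\|_\tau^2$. Hence
$$
\|e^{\imath tH_L}\Phi_t-e^{\imath sH_L}\Phi_s\|_L^2\;=\;2\,\Re e\,(g(\infty)-g(0))\;\leq\;2\int_0^\infty db\;|g'(b)|\mbox{ . }
$$
In $g'$ one can replace $H$ by $-W_L$, because $H_L$ commutes with $U$. With $\sigma$ denoting the indicator function of the support of $W_L$, this leads to
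$$
|g'(b)|\;\leq\;\|W\|\,\Big(\|\Sigma\Phi_{t+b}\|_\tau\,\|\sigma U\Phi_{s+b}\|_L+\|\sigma U^*\Phi_{t+b}\|_L\,\|\Sigma\Phi_{s+b}\|_\tau\Big)\mbox{ . }
$$
For finite $L$, it follows from (\ref{eq-kato}) and (\ref{eq-HS}) that
$$
\int_\RR db\;\|\sigma U^{\pm1}\Phi_b\|_L^2\;\leq\;\frac{2\pi}{(2L)^{d-1}}\;\EE\,\Big(\|\sigma(H_L+c_0)^{-1}\|^2_\HS\,\|(H_L+c_0)P\|^2\Big)\;\leq\;c\mbox{ , }
$$
with $c$ independent of $L$, $s$ and $t$. For $L=\infty$, the same bound follows from the version of (\ref{eq-kato}) for $\tau$. Altogether,
\begin{equation}
\label{eq-cauchy}
\|e^{\imath tH_L}\Phi_t-e^{\imath sH_L}\Phi_s\|_L^2\;\leq\;c\;\epsilon(T)\qquad\mbox{uniformly in }L\leq\infty\mbox{ . }
\end{equation}
In particular, $\Omega'_+\Phi$ exists. Consider $H$ and $H'$ as self-adjoint operators of left multiplication on the Hilbert space $L^2(\Mm,\tau)$. The usual intertwining relation then reads $\one_\Gamma(H')\Omega'_+\Phi=\Omega'_+\one_\Gamma(H)\Phi$. The r.h.s. is a limit of families of operator norm at most $|\Gamma|^{1/2}$, and so $\Omega'_+\Phi$ is smooth for $H'$. For $L=\infty$ the whole argument is symmetric in $H$ and $H'$.

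Due to (\ref{eq-cauchy}), it is enough to prove (\ref{eq-finitewall}) at a fixed time $t$. One has
$$
\|(e^{\imath tH_L}-e^{\imath tH'})\Phi_t\|_L\;\leq\;\int_0^t ds\;\|(W-W_L)\,e^{\imath sH'}\Phi_t\|_L\mbox{ . }
$$
On the support of $\chi^L$, the potential $W-W_L$ vanishes except within a fixed distance of the boundary. The family $e^{\imath sH'}\Phi_t$ lies in $\Mm$ and has finite $\tau$-norm, so that its blocks are square summable in the transverse distance. Hence the integrand is bounded and tends to $0$ as $L\to\infty$. \eb

\begin{lem}
\label{lem-opaque}
Both $\|\Sigma_1P'\|_\tau$ and $\|\Sigma_1JP'\|_\tau$ tend to $0$ as $\kappa\to\infty$.
\end{lem}

\bew One has $\|\Sigma_2P'\|^2_\tau\leq c\,\tau(\Sigma_2e^{-H'}\Sigma_2)$. By the diamagnetic inequality and the Feynman-Kac formula \cite{Si82}, this is at most a constant times the integral, over $x$ in a bounded part of the slab $|x_k|\leq2$, of the expectation of $\exp(-\kappa\int_0^1ds\,w(b_s))$ for a Brownian bridge $b$ from $x$ to $x$. The bridge almost surely spends a positive amount of time in the set $\{w>0\}$. Thus $\|\Sigma_2P'\|_\tau\to0$ by dominated convergence.

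Next let $\zeta$ be a smooth function of $x_k$ with $\Sigma_1\leq\zeta\leq\Sigma_2$. For $\phi$ in the domain of $H'$,
$$
\frac12\sum_l\|D_l\,\zeta\phi\|^2\;=\;\Re e\,\langle\zeta\phi|\zeta H'\phi\rangle+\frac12\,\|\zeta'\phi\|^2-\langle\zeta\phi|(V_0+V_\om+W)\zeta\phi\rangle\mbox{ . }
$$
As $W\geq0$, this implies $\|\Sigma_1J\phi\|^2\leq c\,(\|\Sigma_2\phi\|^2+\|\Sigma_2H'\phi\|^2)$ with $c$ independent of $\kappa$. Since $H'P'$ is bounded uniformly in $\kappa$, it follows that $\|\Sigma_1JP'\|_\tau\leq c\,\|\Sigma_2P'\|_\tau$. \eb

\begin{prop}
\label{prop-alloy}
Under the hypothesis {\rm (C1)}, one has $\Vv_I=0$ in the bulk.
\end{prop}

\bew Suppose $\Vv_I\neq0$. As $\TV(\Vv_I)=0$ by Lemma~\ref{lem-current}, the projection $Q=\one_{(0,\infty)}(\Vv_I)$ is non-zero. Proposition~\ref{prop-smooth} provides a smooth family $\Psi=Q\Psi\neq0$, which does not depend on $\kappa$.

Let us first check that the states in the range of $Q$ cross from left to right:
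\begin{equation}
\label{eq-cross}
\mbox{s-}\!\!\lim_{t\to-\infty}\Pi\,e^{-\imath tH}Q\;=\;0\mbox{ , }\qquad
\mbox{s-}\!\!\lim_{t\to+\infty}(1-\Pi)\,e^{-\imath tH}Q\;=\;0\mbox{ . }
\end{equation}
The operators $\Vv_{I'}$ for growing intervals $I'$ are the restrictions of one self-adjoint operator $\Vv$. The vectors $f(H)\phi$ with $f\in C_c^\infty(\RR)$ and $\phi$ in the domain of $X$ span a core of $\Vv$. On this core, $\alpha_t(X)/t\to\Vv$ almost surely by (\ref{eq-heis}) and (\ref{eq-strong}). This implies strong resolvent convergence. For $\psi=Q\psi$ and every $\epsilon>0$, the upper limits of the two norms in question are therefore at most $\|\one_{(-\infty,\epsilon]}(\Vv)\psi\|$. This proves (\ref{eq-cross}).

Now scatter $\Psi$ at the infinite wall. By Lemma~\ref{lem-rosenblum}, $\Phi=\Omega'_-\Psi$ is smooth for $H'$, and $\tilde\Psi=\lim_{t\to+\infty}e^{\imath tH}e^{-\imath tH'}\Phi$ exists and is smooth for $H$. It satisfies $\Omega'_+\tilde\Psi=\Phi$. Its reflected part $\Theta=(1-Q)\tilde\Psi$ is also smooth for $H$. Using (\ref{eq-finitewall}),
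$$
\|\Theta\|_\tau^2\;=\;\langle\Theta,\tilde\Psi\rangle_\tau\;=\;\langle\Omega'_+\Theta,\Omega'_-\Psi\rangle_\tau\;=\;\lim_{L\to\infty}\;\langle\Theta,(\Omega^L_+)^*\Omega^L_-\Psi\rangle_L\;=\;0\mbox{ , }
$$
because the scattering operator of each finite wall commutes with $Q$ by Proposition~\ref{prop-analytic}. Hence $\tilde\Psi=Q\tilde\Psi$.

The family $\Phi(t)=e^{-\imath tH'}\Phi$ is asymptotic to $e^{-\imath tH}\Psi$ in the past and to $e^{-\imath tH}\tilde\Psi$ in the future. By (\ref{eq-cross}) and dominated convergence, $\langle\Phi(t),\Pi\,\Phi(t)\rangle_\tau$ passes from $0$ at $t=-\infty$ to $\|\tilde\Psi\|_\tau^2=\|\Psi\|_\tau^2$ at $t=+\infty$. Integrating its derivative and using (\ref{eq-kato}) for $H'$,
$$
\|\Psi\|_\tau^2\;=\;\int_\RR dt\;\Re e\,\langle\theta'(X)\Phi(t),J\Phi(t)\rangle_\tau\;\leq\;2\pi\,\|\theta'\|_\infty\,\|\Sigma_1P'\|_\tau\,\|\Sigma_1JP'\|_\tau\mbox{ . }
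$$
For large $\kappa$ this contradicts Lemma~\ref{lem-opaque}. \eb

\section{Absence of ballistic transport in the bulk}

The Kubo formula expresses the conductivity through the current-current correlation measure \cite{BES}. It is defined on products of bounded intervals by $m_k(\Gamma\times\Gamma')=\|\one_\Gamma(H)J\,\one_{\Gamma'}(H)\|_\TV^2$. Its restriction to the diagonal $E=E'$ gives the Drude weight.

\begin{thm}
\label{thm-bulk}
Let $H$ be a bulk operator satisfying {\rm (D)}, {\rm (C1)} or {\rm (C2)}. Then almost surely
$$
\lim_{t\to\pm\infty}\;\frac{1}{t^2}\;\big\|\,|\vec X|\,e^{-\imath tH_\om}\psi\,\big\|^2\;=\;0
$$
for all $\psi$ in the domain of $|\vec X|$ which, in the continuous case, also lie in the form domain of $H_0$. For non-random $\psi$, the disorder average converges to $0$ as well. The measures $m_k$ give no weight to the diagonal.
\end{thm}

\bew One has $\Vv_I=0$ for every direction $k$ and every $I$. In the case (C1), this is Proposition~\ref{prop-alloy}. In the other two cases, Corollary~\ref{cor-singular} and Theorem~\ref{thm-ergodic} give $\Vv_I=a(H)P\Pac$ with a real non-random function $a$. Then Lemma~\ref{lem-current} shows $\TV(\Vv_I^2)=\TV(\Vv_I\,a(H))=0$.

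Now use (\ref{eq-heis}) and split $\psi=P\psi+(1-P)\psi$ under the integral. By (\ref{eq-strong}),
$$
\limsup_{t\to\pm\infty}\;\frac{1}{|t|}\,\|Xe^{-\imath tH}\psi\|\;\leq\;\sup_{s\in\RR}\;\|J\,e^{-\imath sH}(1-P)\psi\|\mbox{ . }
$$
The r.h.s. is bounded by $c\,\|(1-P)\psi\|$ in the discrete case and by $c\,\|(H+c_0)^{1/2}(1-P)\psi\|$ in the continuous one. It tends to $0$ along a sequence of intervals exhausting $\RR$. The same bounds without the factor $1-P$ are uniform in $\om$, so the averaged statement follows by dominated convergence. Finally,
$$
\Big\|\frac1t\int_0^tds\;\alpha_s(PJP)\Big\|_\TV^2\;=\;\int_{I\times I}m_k(dE,dE')\;\left(\frac{\sin(t(E-E')/2)}{t(E-E')/2}\right)^2\mbox{ . }
$$
Letting $t\to\infty$ shows that the weight of the diagonal in $I\times I$ is $\|\Vv_I\|_\TV^2=0$. \eb

\section{Link to the quantized edge currents}

On the half-space, let $\vec\nu=(\nu_1,\ldots,\nu_{d-1})$ be the vector formed by the constants of Lemma~\ref{lem-current}. By (\ref{eq-current}), $\nu_k/2\pi$ is the boundary current per unit energy, namely the edge conductance. Suppose that $\Delta$ is a gap of the bulk operator. For $d=2$, the constant $\nu_1$ is the quantity shown in \cite{KRS,KS} to be a Fredholm index. For discrete models in any dimension, $\nu_k$ is up to a sign the Chern number of the bulk Fermi projection in the directions $k$ and $d$ \cite{PS}. These identifications give the following theorem its meaning, but do not enter its proof.

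\begin{thm}
\label{thm-edge}
Let $H$ be a half-space operator satisfying {\rm (D)} or {\rm (C2)}, and let $\Delta$ be admissible. Almost surely, the following holds for all $k\leq d-1$ and all $\psi$ in the domain of $X_k$ whose spectral support is a compact subset of $\Delta$.

\vspace{.1cm}

\noindent {\rm (i)} If $\nu_k=0$, then $\|X_k\,e^{-\imath tH}\psi\|=o(|t|)$.

\vspace{.1cm}

\noindent {\rm (ii)} If $\vec\nu\neq0$, then $0<n(E)<\infty$ for almost all $E\in\Delta$, and
$$
\lim_{t\to\pm\infty}\;\frac1t\;e^{\imath tH}X_k\,e^{-\imath tH}\,\psi\;=\;\frac{\nu_k}{2\pi\,n(H)}\;\Pac\,\psi\mbox{ . }
$$
\end{thm}

\bew By (\ref{eq-heis}) and (\ref{eq-strong}), $\alpha_t(X_k)\psi/t$ converges to $\Vv_I\psi$ if $\psi=P\psi$. Corollary~\ref{cor-singular} and Theorem~\ref{thm-ergodic} give $\Vv_I=a(H)P\Pac$. Inserting this into (\ref{eq-current}), one finds
$$
a(E)\,n(E)\;=\;\frac{\nu_k}{2\pi}\qquad\mbox{for almost all }E\in I\mbox{ . }
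$$
The set $\{n=0\}$ almost surely carries no absolutely continuous states, because $\TV$ is faithful. Hence $\nu_k=0$ implies $\Vv_I=0$. If some component of $\vec\nu$ is non-zero, then $n>0$ almost everywhere, and the identity determines $a$ in every direction. Exhausting $\Delta$ by countably many intervals $I$ concludes the proof. \eb

Thus the disorder enters the asymptotic velocity of the extended boundary states only through the scalar factor $n(E)$. Whether ballistic motion occurs in a gap, and in which direction, is decided by the quantized edge currents alone.

\begin{thebibliography}{LSSW}

\bibitem[AW]{AW} M. Aizenman, S. Warzel, {\sl Absolutely continuous spectrum implies ballistic transport for quantum particles in a random potential on tree graphs}, J. Math. Phys. {\bf 53}, 095205 (2012).

\bibitem[AK]{AK} J. Asch, A. Knauf, {\sl Motion in periodic potentials}, Nonlinearity {\bf 11}, 175--200 (1998).

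\bibitem[BF]{BF} L. Balents, M. P. A. Fisher, {\sl Chiral surface states in the bulk quantum Hall effect}, Phys. Rev. Lett. {\bf 76}, 2782--2785 (1996).

\bibitem[BY]{BY} S. Becker, M. Yang, {\sl Don't mind the gap: absolutely continuous edge spectrum in a mobility gap}, arXiv:2609.25000 (2026).

\bibitem[BES]{BES} J. Bellissard, A. van Elst, H. Schulz-Baldes, {\sl The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. {\bf 35}, 5373--5451 (1994).

\bibitem[BDH]{BDH} A. Black, R. Drogin, F. Hern\'andez, {\sl Self-consistent equations and quantum diffusion for the Anderson model}, preprint (2025).

\bibitem[BW]{BW} A. Bols, A. H. Werner, {\sl Absolutely continuous edge spectrum of Hall insulators on the lattice}, Ann. Henri Poincar\'e {\bf 23}, 549--554 (2022).

\bibitem[CP]{CP} R. W. Carey, J. D. Pincus, {\sl Mosaics, principal functions, and mean motion in von Neumann algebras}, Acta Math. {\bf 138}, 153--218 (1977).

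\bibitem[CD]{CD} J. T. Chalker, A. Dohmen, {\sl Three-dimensional disordered conductors in a strong magnetic field: surface states and quantum Hall plateaus}, Phys. Rev. Lett. {\bf 75}, 4496--4499 (1995).

\bibitem[DP]{DP} S. De Bi\`evre, J. V. Pul\'e, {\sl Propagating edge states for a magnetic Hamiltonian}, Math. Phys. Electron. J. {\bf 5}, Paper 3 (1999).

\bibitem[ESY]{ESY} L. Erd\H{o}s, M. Salmhofer, H.-T. Yau, {\sl Quantum diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math. {\bf 200}, 211--277 (2008).

\bibitem[FGW]{FGW} J. Fr\"ohlich, G. M. Graf, J. Walcher, {\sl On the extended nature of edge states of quantum Hall Hamiltonians}, Ann. Henri Poincar\'e {\bf 1}, 405--442 (2000).

\bibitem[GKS]{GKS} F. Germinet, A. Klein, J. H. Schenker, {\sl Dynamical delocalization in random Landau Hamiltonians}, Ann. of Math. {\bf 166}, 215--244 (2007).

\bibitem[H\"or]{Hor} L. H\"ormander, {\sl The Analysis of Linear Partial Differential Operators III} (Springer, 1985).

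\bibitem[JL]{JL} V. Jak\v{s}i\'c, Y. Last, {\sl Spectral structure of Anderson type Hamiltonians}, Invent. Math. {\bf 141}, 561--577 (2000).

\bibitem[KRS]{KRS} J. Kellendonk, T. Richter, H. Schulz-Baldes, {\sl Edge current channels and Chern numbers in the integer quantum Hall effect}, Rev. Math. Phys. {\bf 14}, 87--119 (2002).

\bibitem[KS]{KS} J. Kellendonk, H. Schulz-Baldes, {\sl Quantization of edge currents for continuous magnetic operators}, J. Funct. Anal. {\bf 209}, 388--413 (2004).

\bibitem[Lan]{Lan} E. C. Lance, {\sl Ergodic theorems for convex sets and operator algebras}, Invent. Math. {\bf 37}, 201--214 (1976).

\bibitem[LPV]{LPV} D. Lenz, N. Peyerimhoff, I. Veseli\'c, {\sl Groupoids, von Neumann algebras and the integrated density of states}, Math. Phys. Anal. Geom. {\bf 10}, 1--41 (2007).

\bibitem[LSSW]{LSSW} Q. Li, J. Shen, R. Shi, L. Wang, {\sl Perturbations of self-adjoint operators in semifinite von Neumann algebras: Kato-Rosenblum theorem}, J. Funct. Anal. {\bf 275}, 259--287 (2018).

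\bibitem[OA1]{OA1} OpenAI, {\sl Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, github.com/openai/math (2026).

\bibitem[OA2]{OA2} OpenAI, {\sl Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint, github.com/openai/math (2026).

\bibitem[PS]{PS} E. Prodan, H. Schulz-Baldes, {\sl Bulk and Boundary Invariants for Complex Topological Insulators} (Springer, 2016).

\bibitem[RaS]{RaS} C. Radin, B. Simon, {\sl Invariant domains for the time-dependent Schr\"odinger equation}, J. Differential Equations {\bf 29}, 289--296 (1978).

\bibitem[RS]{RS} M. Reed, B. Simon, {\sl Methods of Modern Mathematical Physics III, IV} (Academic Press, 1979, 1978).

\bibitem[Si82]{Si82} B. Simon, {\sl Schr\"odinger semigroups}, Bull. Amer. Math. Soc. {\bf 7}, 447--526 (1982).

\bibitem[Si90]{Si90} B. Simon, {\sl Absence of ballistic motion}, Commun. Math. Phys. {\bf 134}, 209--212 (1990).

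\bibitem[Si00]{Si00} B. Simon, {\sl Schr\"odinger operators in the twenty-first century}, in: Mathematical Physics 2000, 283--288 (Imperial College Press, 2000).

\bibitem[Si05]{Si05} B. Simon, {\sl Trace Ideals and Their Applications}, 2nd edition (AMS, 2005).

\bibitem[Yaf]{Yaf} D. R. Yafaev, {\sl Mathematical Scattering Theory: General Theory} (AMS, 1992).

\end{thebibliography}

\end{document}
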